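\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{\bf The diagonal cycle of a maximal curve over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\cC{\mathcal C}
\def\cO{\mathcal O}
\def\K{\mathbb K}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\fqq{{\mathbb F}_{q^2}}
\def\CH{{\rm CH}}
\def\Res{{\rm Res}}
\def\tr{{\rm tr}}
\def\pr{{\rm pr}}
\def\PI{P_\infty}
\newcommand{\ha}{{\textstyle\frac12}}
\begin{document}
\maketitle

\begin{abstract}
The order of the Gross--Schoen cycle of an $\fqq$-maximal curve
divides $q(q+1)$, with equality for the Hermitian curve ($q>2$) and
for the Giulietti--Korchm\'aros curve. In odd characteristic, the
cycle is algebraically non-trivial on every maximal curve whose genus
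exceeds an explicit bound.
\end{abstract}

\section{Introduction}

Let $q=p^s$ with $p$ prime. Curves are non-singular, projective and
geometrically irreducible. A curve $\cX$ of genus $g$ over $\fqq$ is
maximal if it has $q^2+1+2gq$ rational points; equivalently, the
Frobenius endomorphism of its Jacobian is $-q$. The Hermitian curve
and the curves it covers are maximal. For $q=n^3>8$, Giulietti and
Korchm\'aros \cite{GK} found a maximal curve, the GK-curve, which the
Hermitian curve does not cover. Generalisations are given in
\cite{GGS,BM}, an example over ${\mathbb F}_{11^2}$ in \cite{BMN}, and
a classification in the range $g\geq\ha q^{5/3}$, $q\geq125$, in
\cite{MW}.

The zeta function of a maximal curve records only its genus. A finer
invariant is the modified diagonal of Gross and Schoen \cite{GS}, the
counterpart on $\cX^3$ of the Ceresa cycle \cite{Ce}. For a rational
point $e$, this is the homologically trivial one-cycle
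\begin{align*}
\Delta_e={}&\{(x,x,x)\}-\{(x,x,e)\}-\{(x,e,x)\}-\{(e,x,x)\}\\
&+\{(x,e,e)\}+\{(e,x,e)\}+\{(e,e,x)\}.
\end{align*}
Rational equivalence is taken over $\fqq$, and algebraic equivalence
over its algebraic closure $\K$. Over a finite field $\Delta_e$ has
finite order \cite{So}. If $\cX$ is hyperelliptic and $e$ is a
Weierstrass point, then $6\Delta_e=0$, see \cite{GS}.

In this paper the following results are proved.
\begin{itemize}
\item[(A)] On every $\fqq$-maximal curve, $q(q+1)\Delta_e$ is
rationally trivial and $q\Delta_e$ is algebraically trivial.
\item[(B)] If $p$ is odd, then $\Delta_e$ is algebraically non-trivial
on every $\fqq$-maximal curve with $2g>(p-1)((s-1)q+1)$.
\item[(C)] On the Hermitian curve with $q>2$, and on the GK-curve, the
order of $\Delta_e$ is exactly $q(q+1)$ modulo rational equivalence
and exactly $q$ modulo algebraic equivalence.
\end{itemize}
For $q=p$, the bound in (B) is Ekedahl's bound $\ha(p-1)$ for the
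genus of a superspecial hyperelliptic curve \cite{Ek}, now obtained
from the triviality of $\Delta_e$ alone. In a fixed characteristic,
(B) covers all maximal curves from genus of order $q\log q$ on, far
below the range of \cite{MW}. Gordon and Joshi \cite{GJ} showed that
the codimension two Griffiths group of a supersingular abelian variety
over $\K$ is at most $p$-primary torsion. By (C), cubes of maximal
curves carry Griffiths classes of arbitrarily large $p$-power order.

These results do not classify maximal curves, and they do not decide
whether the Hermitian curve fails to cover some
${\mathbb F}_{p^2}$-maximal curve for every large prime $p$. The bound
in (B) is sharp for $q=p\geq5$, but no sharpness is claimed for
$s\geq2$.

\section{An upper bound on the order}\label{upper}

In this section $\cX$ is $\fqq$-maximal and $e\in\cX(\fqq)$.

\begin{theorem}\label{thA}
The cycle $q(q+1)\Delta_e$ is rationally trivial, and $q\Delta_e$ is
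algebraically trivial.
\end{theorem}

The proof splits the Frobenius morphism into two halves. Let
$\cX'=\cX^{(q)}$, which is again maximal, and let
$\varphi:\cX\to\cX'$ and $\psi:\cX'\to\cX$ be the relative Frobenius
morphisms of degree $q$. Put $e'=\varphi(e)$, $\Delta=\Delta_e$ and
$\Delta'=\Delta_{e'}$.

A correspondence between two curves acts on the one-cycles of a triple
product through any one factor, which is indicated by a subscript.
Actions through different factors commute. Let $\pi$ be the identity
minus the push-forward by the constant map to the base point. If
$\delta,\delta'$ are the small diagonals, then
$\Delta=\pi_1\pi_2\pi_3\delta$ and $\Delta'=\pi_1\pi_2\pi_3\delta'$.
Since $\varphi^*e'=qe$ and $\psi^*e=qe'$, the correspondence $\pi$
commutes with $\varphi_*,\varphi^*,\psi_*,\psi^*$.

\begin{lemma}\label{halves}
For $i=1,2,3$, modulo rational equivalence,
$$\varphi_i^*\Delta'=-\psi_{i*}\Delta',\qquad
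\psi_i^*\Delta=-\varphi_{i*}\Delta,\qquad
\psi_{i*}\varphi_{i*}\Delta=-q\Delta.$$
\end{lemma}
\begin{proof}
On the Jacobian of $\cX$ we have
$\psi_*\varphi_*=-q=-\varphi^*\varphi_*$. Hence $\varphi^*+\psi_*$
vanishes on the Jacobian of $\cX'$. By the see-saw principle, its
divisor on $\cX'\times\cX$ is linearly equivalent to a sum of fibres.
Restriction to $e'\times\cX$ and to $\cX'\times e$ identifies this sum
as $(q+1)(\cX'\times e+e'\times\cX)$.

The correspondence $\cX'\times e$ kills the image of $\pi$. The action
of $e'\times\cX$, say through the first factor, factors through
intersection with $e'\times\cX'\times\cX'$. This takes $\pi_1\delta'$
to the point $(e',e')$, which is killed by $\pi_2$. So both
correspondences kill $\Delta'$, and the first formula follows. The
second is symmetric to it. The third follows from the second, as
$\psi_{i*}\psi_i^*=q$.
\end{proof}

\begin{lemma}\label{kill}
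The cycle $q(q+1)\Delta$ is rationally trivial.
\end{lemma}
\begin{proof}
Both $\varphi_1^*\delta'$ and $\varphi_{2*}\varphi_{3*}\delta$ are the
reduced curve $\{(x,\varphi(x),\varphi(x))\}$. Applying
$\pi_1\pi_2\pi_3$ gives
$\varphi_1^*\Delta'=\varphi_{2*}\varphi_{3*}\Delta$. In the same way,
$\psi_2^*\Delta=\psi_{1*}\psi_{3*}\Delta'$. By Lemma \ref{halves},
$$\varphi_{2*}\Delta=-\psi_{3*}\psi_{1*}\Delta'
=\psi_{3*}\varphi_1^*\Delta'
=\varphi_{2*}\psi_{3*}\varphi_{3*}\Delta=-q\,\varphi_{2*}\Delta.$$
Thus $(q+1)\varphi_{2*}\Delta=0$, and it remains to apply $\psi_{2*}$.
\end{proof}

The next lemma follows the approach of \cite{GJ}. Applied to
$q\Delta$, it completes the proof of Theorem \ref{thA}.

\begin{lemma}
Let $Y=\cX^3$ over $\K$. Every class in $\CH^2(Y)$ of finite order
prime to $p$ is algebraically trivial.
\end{lemma}
\begin{proof}
Let $\ell\neq p$. Bloch's map from the $\ell$-primary torsion of
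$\CH^2(Y)$ to $H^3(Y,\Q_\ell/\Z_\ell(2))$ is compatible with
correspondences \cite{Bl}, and it is injective by the
Merkurjev--Suslin theorem, see \cite{CTSS}. The integral cohomology of
$Y$ is torsion-free, so the target is a quotient of
$H^3(Y,\Q_\ell(2))$. By the K\"unneth formula $H^3=H^2\cup H^1$, and
$H^2(Y,\Q_\ell(1))$ is spanned by divisors since the Jacobian of $\cX$
is supersingular. Therefore the target is generated by the images of
the products $D\cdot a$, where $D$ is a divisor and $a$ is an
$\ell$-primary torsion point of ${\rm Pic}^0(Y)$. These products are
algebraically trivial.
\end{proof}

\section{Residues along one-cycles}\label{res}

The $p$-part of the order is detected by residues of Witt
differentials. The notation $W_l\Omega^i,F,V$ is that of \cite{Il}. On
$W_l\cO$, the letter $F$ denotes the endomorphism raising every
component to the $p$-th power, and $[a]$ is the Teichm\"uller
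representative. The Cartier operator is denoted by $C$.

Let $s\geq1$ and $l\in\{1,s\}$. On a smooth variety over a perfect
field of characteristic $p$, define subsheaves
$0=B_0\subset B_1\subset\cdots\subset B_s$ of $W_l\Omega^1$ as follows.
\begin{itemize}
\item If $l=1$, then $B_1=d\cO$ and $B_{j+1}/B_1=C^{-1}(B_j)$. On a
curve, $B_s$ is the kernel of $C^s$.
\item If $l=s$, then $B_j=dV^{s-j}W_j\cO$. Thus $B_s=dW_s\cO$.
\end{itemize}
In both cases the $B_j$ are preserved by pull-back, and $B_s$ is
stable under multiplication by $F^sW_l\cO$.

We use the following known facts, where $\nu=W_l\Omega^1_{\log}$.
\begin{itemize}
\item[(a)] The kernel of $d$ on $W_s\cO$ is $F^sW_s\cO$
\cite[I.3.21]{Il}. The sequence
$$0\to\nu\to W_l\Omega^1\xrightarrow{1-F}W_l\Omega^1/B_1\to0$$
is exact in the \'etale topology \cite[\S1.4]{CTSS}. For $l=1$, the
map $F$ here is $C^{-1}$.
\item[(b)] On a curve $\cC$ over $\K$ there are local residues
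$\Res_P$ with values in $W_l(\K)$. They vanish on $B_s$ and commute
with the reduction $W_l\to W_1$. Their sum defines
$\Res:H^1(\cC,W_l\Omega^1)\to W_l(\K)$; see \cite{Ru}.
\item[(c)] If $\cC$ is defined over a finite field $k$, there is a
trace $\tr_\cC:H^2_{\rm et}(\cC,\nu)\to\Z/p^l$. Its composite with the
map $H^1(\cC,W_l\Omega^1)\to H^2_{\rm et}(\cC,\nu)$ coming from (a) is
${\rm Tr}_{W_l(k)/(\Z/p^l)}\circ\Res$, up to a fixed sign
\cite[\S1]{Mi}.
\item[(d)] Let $Y$ be smooth and projective over a finite field, and
let $\gamma\in H^2_{\rm et}(Y,\nu)$. Attach to each irreducible
one-dimensional subvariety the trace of $\gamma$ on its normalisation.
The resulting function on one-cycles factors through $\CH_1(Y)$, since
it is the pairing of $\gamma$ with the cycle class of Gros \cite{Gr}.
\end{itemize}

Now let $Y$ be smooth and projective over $\K$, and let
$\alpha\in H^1(Y,W_l\Omega^1/B_s)$. By (b), $\Res$ factors through
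$H^1(\cC,W_l\Omega^1/B_s)$ on every curve $\cC$. For a one-cycle
$Z=\sum n_iZ_i$, with $\cC_i$ the normalisation of $Z_i$, put
$$I_\alpha(Z)=\sum n_i\,\Res(\alpha|_{\cC_i})\in W_l(\K).$$

\begin{lemma}\label{inv}
If $Z$ is algebraically trivial, then $I_\alpha(Z)=0$.
\end{lemma}
\begin{proof}
For $1\leq j<s$, the map $F$ induces a bijection
$B_j/B_{j-1}\to B_{j+1}/B_j$. For $l=1$ this holds because $C^{-1}$ is
injective. For $l=s$, by (a), the map $a\mapsto dV^{s-j}[a]$
identifies $\cO/\cO^{q}$ with $B_j/B_{j-1}$, and $FdV=d$ gives the
claim. Passing to graded pieces shows that $1-F:B_{s-1}\to B_s/B_1$ is
bijective. Hence (a) yields an exact sequence
$$0\to\nu\to W_l\Omega^1/B_{s-1}\xrightarrow{1-F}W_l\Omega^1/B_s\to0.$$
Let $\partial$ be its connecting map. It commutes with pull-back and
is compatible with the connecting map of (a).

Suppose first that $Z$ is rationally trivial. Choose a finite field
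$k$ over which $Y$, $\alpha$, the $Z_i$ and the rational equivalence
are defined. For $c\in W_l(k)$, apply (c) and (d) to
$\gamma=\partial(c\alpha)$. This gives
${\rm Tr}_{W_l(k)/(\Z/p^l)}(cI_\alpha(Z))=0$. The trace form of
$W_l(k)$ is perfect, so $I_\alpha(Z)=0$.

Thus $I_\alpha$ is a homomorphism on $\CH_1(Y)$ whose values are
killed by $p^l$. The algebraically trivial classes form a divisible
group, being generated by images of Jacobians over $\K$. So $I_\alpha$
vanishes on them.
\end{proof}

\begin{proposition}\label{key}
Let $\cX$ be any curve over $\K$, and let
$$f\in H^0(\cX,W_l\cO/F^sW_l\cO),\qquad \omega\in H^0(\cX,B_s).$$
Let $t$ be a local parameter at a point $P$, and represent $f$ by a
Witt vector regular at $P$. If $r\Delta_e$ is algebraically trivial,
then
$$r\,\Res_P\bigl([t]^{-q}f\omega\bigr)=0\quad\mbox{in } W_l(\K).$$
\end{proposition}
\begin{proof}
Cover $\cX$ by $\cX\setminus\{P\}$ and a small neighbourhood of $P$.
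Let $\beta\in H^1(\cX,W_l\cO)$ be the class of the cocycle $[t]^{-1}$.
Since $B_s$ is stable under $F^sW_l\cO$, the product
$\pr_1^*f\cdot\pr_2^*\omega$ is a well-defined global section of
$W_l\Omega^1/B_s$ on $\cX^3$. For the same reason, $W_l\cO$ acts on
this sheaf through $F^s$. Put
$$\alpha=F^s(\pr_3^*\beta)\cdot\pr_1^*f\cdot\pr_2^*\omega
\in H^1(\cX^3,W_l\Omega^1/B_s).$$
Each of $f,\omega,\beta$ pulls back to zero under a constant map. So
$\alpha$ vanishes on all components of $\Delta_e$ other than the small
diagonal. There it is represented by the cocycle $[t]^{-q}f\omega$.
Hence $I_\alpha(\Delta_e)=\pm\Res_P([t]^{-q}f\omega)$, and Lemma
\ref{inv} applies.
\end{proof}

Maximality supplies many such $f$ and $\omega$. Part (i) of the next
lemma is known, see \cite{GT}.

\begin{lemma}\label{max}
Let $\cX$ be $\fqq$-maximal and put $U=H^0(\cX,\cO/\cO^q)$, all
cohomology being taken over $\K$. Then:
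\begin{itemize}
\item[\rm(i)] $C^s$ vanishes on $H^0(\cX,\Omega^1)$;
\item[\rm(ii)] every element of $U$ lifts to
$H^0(\cX,W_s\cO/F^sW_s\cO)$;
\item[\rm(iii)] $dU=C^{s-1}H^0(\cX,\Omega^1)$.
\end{itemize}
\end{lemma}
\begin{proof}
On $H^1_{\rm cris}(\cX/W(\fqq))$ we have $F^{2s}=-q=-F^sV^s$, whence
$F^s=-V^s$. So the scalar extension $M$ to $W(\K)$ satisfies
$F^sM=V^sM$. Recall from \cite{Il,Od} that
$$H^1(W_j\cO)=M/V^jM,\qquad H^1_{\rm dR}=M/pM,\qquad
H^0(\Omega^1)=VM/pM,$$
and that $V$ induces $C$ on the last space. Now
$V^{s+1}M=VF^sM\subset pM$ gives (i).

Also, $F^s$ vanishes on $H^1(W_s\cO)$ and on $H^1(\cO)$. The
connecting maps therefore identify $H^0(W_s\cO/F^sW_s\cO)$ with
$H^1(W_s\cO)$, and $U$ with $H^1(\cO)$. As $H^1(W_s\cO)\to H^1(\cO)$
is onto, (ii) follows.

Let $f\in U$ have local representatives $f_i$, with
$f_i-f_j=b_{ij}^q$. The map $F^s$ takes any de Rham class above
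$(b_{ij})$ to the class of the \v{C}ech--de Rham cocycle
$(b_{ij}^q,0)$, which is cohomologous to $(0,\pm df)$. Hence
$dU=F^sH^1_{\rm dR}=V^sH^1_{\rm dR}=C^{s-1}H^0(\Omega^1)$.
\end{proof}

\section{Maximal curves of large genus}\label{large}

\begin{theorem}\label{thB}
Let $q=p^s$ be odd and let $\cX$ be an $\fqq$-maximal curve of genus
$g$. If $\Delta_e$ is algebraically trivial, then
$$2g\leq(p-1)\bigl((s-1)q+1\bigr).$$
\end{theorem}

The vanishing of $C^j$ makes $p^j$ a non-gap at every point, and this
is the source of the genus bounds in \cite{Re}. The triviality of
$\Delta_e$ produces further non-gaps.

\begin{lemma}\label{nongap}
Assume that $\Delta_e$ is algebraically trivial and that $C^j$
vanishes on $H^0(\cX,\Omega^1)$, with $j\geq1$. If a section
$f\in H^0(\cX,\cO/\cO^{p^j})$ has a local representative of order $i$
at $P$, where $0\leq i<p^j$, then $p^j-i$ is a non-gap at $P$.
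\end{lemma}
\begin{proof}
Otherwise some holomorphic differential $\omega$ has order $p^j-i-1$
at $P$, so that $\Res_P(t^{-p^j}f\omega)\neq0$. This contradicts
Proposition \ref{key}, used with $l=1$ and with $j$ in place of $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
We may assume $g>0$. Let $j$ be the least integer for which $C^j$
vanishes on $H^0(\Omega^1)$. By Lemma \ref{max}, $1\leq j\leq s$.

Suppose first that $j<s$. By Serre duality, $F^j=0$ and
$F^{j-1}\neq0$ on $H^1(\cO)$. Choose $\beta$ with
$F^{j-1}\beta\neq0$, and let $f\in H^0(\cO/\cO^{p^j})$ correspond to
it. Then $df\neq0$, since otherwise the $p$-th roots of the local
representatives would trivialise $F^{j-1}\beta$. At a point $P$ where
$df$ does not vanish, the sections $1,f,f^p,\ldots,f^{p^{j-1}}$ have
representatives of orders $0,1,p,\ldots,p^{j-1}$. By Lemma
\ref{nongap}, $p^j$ and all $p^j-p^i$ with $0\leq i<j$ are non-gaps.
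If $0\leq\varepsilon<p^j$ has digit sum $\sigma$ in base $p$, then
$\sigma p^j-\varepsilon$ is a non-gap. So at most $\sigma$ gaps are
congruent to $-\varepsilon$ modulo $p^j$. Summing over $\varepsilon$
gives $2g\leq j(p-1)p^j$, which is stronger than the assertion.

Now let $j=s$, and put $Q=q/p$. The space
$S=dU=C^{s-1}H^0(\Omega^1)$ is non-zero. Let $P$ be a general point.
By the $p$-adic criterion \cite[Corollary 1.9]{SV}, the orders at $P$
of elements of $S$ which are less than $p$ form an interval
$0,1,\ldots,h-1$. No exact differential has order $p-1$, so
$1\leq h\leq p-1$. Each description of $S$ yields non-gaps at $P$.

Since $S=dU$, for $1\leq i\leq h$ some $f\in U$ has a representative
of order $i$. Applying Lemma \ref{nongap} to the powers $f^{p^k}$
shows that
\begin{equation}\label{ng}
q-ip^k\ \mbox{ is a non-gap for }1\leq i\leq h,\ 0\leq k\leq s-1.
\end{equation}
On the other hand, if $aQ$ is a gap, a holomorphic differential
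$\omega$ has order $aQ-1$, and $C^{s-1}\omega\in S$ has order $a-1$.
So $aQ$ is a non-gap for $h<a\leq p$. By (\ref{ng}) the same holds for
$p-h\leq a<p$. Put $u=\min(h,p-h-1)$. As $2u+1\leq p$, additivity
shows that $aQ$ is a non-gap for every $a>u$.

For $0\leq\varepsilon<Q$ with digits
$\varepsilon_0,\ldots,\varepsilon_{s-2}$, let
$w(\varepsilon)=\sum_k\lceil\varepsilon_k/h\rceil$. By (\ref{ng}),
$w(\varepsilon)q-\varepsilon$ is a non-gap. Therefore $aQ-\varepsilon$
is a non-gap for $a=pw(\varepsilon)$ and for all
$a>pw(\varepsilon)+u$. The class of $-\varepsilon$ modulo $Q$ thus
contains at most $pw(\varepsilon)-1+u$ gaps if $\varepsilon>0$, and at
most $u$ gaps if $\varepsilon=0$. Hence
\begin{equation}\label{count}
g\leq(s-1)Q\sum_{c=0}^{p-1}\lceil c/h\rceil+(u-1)Q+1.
\end{equation}
For $s=1$ this reads $g\leq u\leq\ha(p-1)$. For $s\geq2$, use
$\lceil c/h\rceil\leq c$ for $c\neq h$. The sum in (\ref{count}) is
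then at most $\ha p(p-1)-(h-1)$. Since $u\leq h$, we obtain
$g\leq\ha(s-1)(p-1)q+1$, and the assertion follows as $p\geq3$.
\end{proof}

For $p\geq5$, consider the maximal hyperelliptic curve $Y^2=X^q+X$, of
genus $\ha(q-1)$. Modulo algebraic equivalence its diagonal cycle is
killed by both $6$ and $q$, so it is trivial. In particular Theorem
\ref{thB} is sharp for $q=p\geq5$.

If the first positive non-gap at a general point exceeds $q/2$, then
$j=s$ and $h\geq\ha(p-1)$ in the above proof. For such curves
(\ref{count}) gives $g<\frac32sq$, with no factor $p$.

\section{The Hermitian curve and the GK-curve}\label{exact}

For $q=n^3$ and $m=n^2-n+1$, the GK-curve has affine equations
\begin{equation}\label{gk}
x^n+x=y^{n+1},\qquad z^m=y^{n^2}-y.
\end{equation}
It lies on the Hermitian surface
\begin{equation}\label{surf}
x^q+x=y^{q+1}+z^{q+1},
\end{equation}
see \cite{GK}. For any $q$, the Hermitian curve is the section $y=0$
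of (\ref{surf}). In this section $\cX$ is either the GK-curve, or the
Hermitian curve with $q>2$.

The following properties hold in both cases; for the GK-curve they are
found in \cite{GK}. There is a single point at infinity $\PI$, where
$x$ and $z$ have poles of orders $q+1$ and $q$. The origin $O$ is the
only zero of $x$, and $z$ is a local parameter there. The first
positive non-gap at $\PI$ is $q$ for the Hermitian curve and
$n^3-n^2+n$ for the GK-curve. The map $z:\cX\to{\mathbb P}^1$ is
Galois over $\fqq$, with a group of order $q$ fixing $\PI$. Finally,
the involution
\begin{equation}\label{invol}
(x,y,z)\mapsto(1/x,-y/x,z/x)
\end{equation}
preserves $\cX$ and interchanges $O$ and $\PI$.

\begin{theorem}\label{thC}
For every $e\in\cX(\fqq)$, the order of $\Delta_e$ is $q(q+1)$ modulo
rational equivalence and $q$ modulo algebraic equivalence.
\end{theorem}

In view of Theorem \ref{thA}, only the lower bounds remain. They are
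given by Lemmas \ref{ppart} and \ref{lpart}.

\begin{lemma}\label{functions}
There is a polynomial $f$ in $x,y,z$ such that both $z$ and $f$ define
elements of $H^0(\cX,\cO/\cO^q)$, and $\Res_O(z^{-q}f\,dz)=1$.
\end{lemma}
\begin{proof}
The function $\tau=z/x$ is a local parameter at $\PI$. Write
$1/x=\xi(\tau)$ and $y/x=\eta(\tau)$ with
$\xi,\eta\in{\mathbb F}_p[[\tau]]$. Here $\xi$ has order $q+1$. On the
Hermitian curve $\eta=0$. On the GK-curve, (\ref{gk}) gives
$y\equiv-z^m\pmod{z^q}$ at $O$, because $mn^2>q$. By (\ref{invol}),
$\eta(\tau)\equiv\tau^m\pmod{\tau^q}$.

With an indeterminate $T$, put
$$\Theta=1+x\,\xi(T)-y\,\eta(T)-zT,\qquad
-\frac{T}{\Theta}\frac{\partial\Theta}{\partial T}
=\sum_{a\geq1}f_aT^a.$$
The $f_a$ are polynomials in $x,y,z$, and $f_1=z$. At $\PI$,
$$\Theta/x=G(\tau,T)=\xi(\tau)+\xi(T)-\eta(\tau)\eta(T)-\tau T.$$
Dividing (\ref{surf}) by $x^{q+1}$ shows that $G(\tau,\tau^q)=0$. The
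series $G$ is symmetric and its lowest term is $-\tau T$. Hence
$$G=(T-\tau^q)(\tau-T^q)E$$
with a unit $E$ of $\K[[\tau,T]]$. The second factor has zero
derivative in $T$. Taking logarithmic derivatives in
$\K((\tau))[[T]]$, we find that $f_a-\tau^{-aq}$ is regular at $\PI$.
So each $f_a$ defines a global section of $\cO/\cO^q$.

Take $f=f_{q-1}$ and put $w=zT$. At $O$, modulo $(z^q,T^q)$, the
series $\Theta$ is $1-w$ for the Hermitian curve and $1-w+w^m$ for the
GK-curve. Call this polynomial $A(w)$. Since $m\equiv1\pmod p$, in
both cases $-wA'/A=1/A-1$. The required residue is therefore the
coefficient of $w^{q-1}$ in $1/A$. For the Hermitian curve it is $1$.
For the GK-curve it is
$$\sum_{j=0}^{n}(-1)^j\binom{q-1-(n^2-n)j}{j}.$$
Every upper entry is congruent to $n-1$ modulo $n$. By Lucas' theorem,
each of the $n$ terms with $j<n$ equals $(-1)^j\binom{n-1}{j}=1$ in
${\mathbb F}_p$, so these terms add up to zero. The last term is
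$(-1)^n\binom{n^2-1}{n}=(-1)^{n+1}=1$ in ${\mathbb F}_p$.
\end{proof}

\begin{lemma}\label{ppart}
If $r\Delta_e$ is algebraically trivial, then $q$ divides $r$.
\end{lemma}
\begin{proof}
By Lemma \ref{max}(ii), the sections $f,z$ of Lemma \ref{functions}
lift to sections $\tilde f,\tilde z$ of $W_s\cO/F^sW_s\cO$. Then
$d\tilde z$ is a global section of $B_s=dW_s\cO$. The Witt vector
$\Res_O([z]^{-q}\tilde f\,d\tilde z)$ has first component $1$, so it
is a unit of $W_s(\K)$. By Proposition \ref{key} with $l=s$, we get
$r=0$ in $W_s(\K)$.
\end{proof}

For the factor $q+1$ we use triple cup products. The change of base
point below is analogous to that for the Ceresa class in \cite{HM}.

\begin{lemma}\label{lpart}
If $r\Delta_e$ is rationally trivial, then $q+1$ divides $r$.
\end{lemma}
\begin{proof}
Let $\Lambda=\Z/(q+1)$, identified with the group of $(q+1)$-st roots
of unity in $\fqq$. Let $H=H^1_{\rm et}(\cX_\K,\Lambda)$. Frobenius
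acts trivially on $H$. So, for each rational point $P$, every $u\in H$
has a unique lift $u_P\in H^1_{\rm et}(\cX,\Lambda)$ over $\fqq$ which
vanishes at $P$. With the trace
$\tr:H^3_{\rm et}(\cX,\Lambda)\to\Lambda$, put
$$T_P(u,v,w)=\tr(u_P\cup v_P\cup w_P).$$
The class $\pr_1^*u_e\cup\pr_2^*v_e\cup\pr_3^*w_e$ vanishes on all
components of $\Delta_e$ but the small diagonal. Its pairing with the
cycle class of $\Delta_e$ is thus $T_e(u,v,w)$, and so $rT_e=0$.

Let $\epsilon\in H^1(\fqq,\Lambda)$ take Frobenius to $1$. Then
$u_P=u_e-a_P(u)\epsilon$, where $a_P(u)$ is the value of $u_e$ on the
Frobenius at $P$. The form
$\theta(v,w)=\tr(\epsilon\cup v_e\cup w_e)$ is, up to sign, the Weil
pairing on $H$. As $\epsilon\cup\epsilon=0$,
$$T_P=T_e-a_P\wedge\theta,$$
where
$$(a\wedge\theta)(u,v,w)
=a(u)\theta(v,w)-a(v)\theta(u,w)+a(w)\theta(u,v).$$
Hence $rT_P=-(ra_P)\wedge\theta$. Since $g\geq2$, evaluation on a
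symplectic basis shows that $a\mapsto a\wedge\theta$ is injective.

Let $P$ be $\PI$ or $O$. It is fixed by a group $G_P$ of $q$
automorphisms whose quotient curve is rational. This group preserves
$T_P$ and $\theta$, hence also $ra_P$. But
$\sum_{\sigma\in G_P}\sigma^*=0$ on $H$, and $q$ is invertible in
$\Lambda$. Therefore $ra_P=0$.

Let $J$ be the Jacobian of $\cX$. The group $J(\fqq)$ is killed by
$q+1$. By class field theory it is dual to $H$, and the class of
$O-\PI$ corresponds to $a_O-a_{\PI}$. Thus $r(O-\PI)$ is principal.
The divisor of $x$ shows that the order of $O-\PI$ divides $q+1$. This
order is a positive non-gap at $\PI$, so it exceeds $\ha(q+1)$. It is
therefore $q+1$.
\end{proof}

The $p$-part of Theorem \ref{thC} passes to every separable covering,
whatever its degree.

\begin{corollary}
Let $\cY\to\cX$ be a separable covering over $\K$. Then the order of
the diagonal cycle of $\cY$ modulo algebraic equivalence is divisible
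by $q$. If $\cY$ is $\fqq$-maximal, this order is $q$.
\end{corollary}
\begin{proof}
For a differential $\omega$ regular at $P$,
$$\Res_P(t^{-q}\omega)=\Res_P(t^{-1}C^s\omega)^q.$$
So Lemma \ref{functions} gives $C^s(f\,dz)\neq0$. The pull-back of
this differential to $\cY$ is non-zero. Choose a point of $\cY$, not
above $\PI$, where it does not vanish. The proof of Lemma \ref{ppart}
applies at this point to the pull-backs of $\tilde f$ and $\tilde z$.
The last assertion follows from Theorem \ref{thA}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} P.~Beelen and M.~Montanucci, A new family of maximal
curves, \emph{J. London Math. Soc.} {\bf 98} (2018).

\bibitem{BMN} P.~Beelen, M.~Montanucci and J.~Niemann, A maximal
function field of genus $17$ over ${\mathbb F}_{11^2}$,
arXiv:2609.11679.

\bibitem{Bl} S.~Bloch, Torsion algebraic cycles and a theorem of
Roitman, \emph{Compositio Math.} {\bf 39} (1979).

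\bibitem{Ce} G.~Ceresa, $C$ is not algebraically equivalent to $C^-$
in its Jacobian, \emph{Ann. of Math.} {\bf 117} (1983).

\bibitem{CTSS} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc and
C.~Soul\'e, Torsion dans le groupe de Chow de codimension deux,
\emph{Duke Math. J.} {\bf 50} (1983).

\bibitem{Ek} T.~Ekedahl, On supersingular curves and abelian
varieties, \emph{Math. Scand.} {\bf 60} (1987).

\bibitem{GGS} A.~Garcia, C.~G\"uneri and H.~Stichtenoth, A
generalization of the Giulietti--Korchm\'aros maximal curve,
\emph{Adv. Geom.} {\bf 10} (2010).

\bibitem{GT} A.~Garcia and S.~Tafazolian, Certain maximal curves and
Cartier operators, \emph{Acta Arith.} {\bf 135} (2008).

\bibitem{GK} M.~Giulietti and G.~Korchm\'aros, A new family of maximal
curves over a finite field, \emph{Math. Ann.} {\bf 343} (2009);
arXiv:0711.0445.

\bibitem{GJ} B.~Gordon and K.~Joshi, Griffiths groups of supersingular
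abelian varieties, \emph{Canad. Math. Bull.} {\bf 45} (2002).

\bibitem{Gr} M.~Gros, Classes de Chern et classes de cycles en
cohomologie de Hodge--Witt logarithmique, \emph{M\'em. Soc. Math.
France} {\bf 21} (1985).

\bibitem{GS} B.~Gross and C.~Schoen, The modified diagonal cycle on
the triple product of a pointed curve, \emph{Ann. Inst. Fourier}
{\bf 45} (1995).

\bibitem{HM} R.~Hain and M.~Matsumoto, Galois actions on fundamental
groups of curves and the cycle $C-C^-$, \emph{J. Inst. Math. Jussieu}
{\bf 4} (2005).

\bibitem{Il} L.~Illusie, Complexe de de Rham--Witt et cohomologie
cristalline, \emph{Ann. Sci. \'Ecole Norm. Sup.} {\bf 12} (1979).

\bibitem{MW} L.~Ma and Y.~Wang, Maximal curves of large genus or with
many automorphisms, arXiv:2612.22937.

\bibitem{Mi} J.~S.~Milne, Values of zeta functions of varieties over
finite fields, \emph{Amer. J. Math.} {\bf 108} (1986).

\bibitem{Od} T.~Oda, The first de Rham cohomology group and
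Dieudonn\'e modules, \emph{Ann. Sci. \'Ecole Norm. Sup.} {\bf 2}
(1969).

\bibitem{Re} R.~Re, The rank of the Cartier operator and linear
systems on curves, \emph{J. Algebra} {\bf 236} (2001).

\bibitem{Ru} K.~R\"ulling, The generalized de Rham--Witt complex over
a field is a complex of zero-cycles, \emph{J. Algebraic Geom.}
{\bf 16} (2007).

\bibitem{So} C.~Soul\'e, Groupes de Chow et $K$-th\'eorie de
vari\'et\'es sur un corps fini, \emph{Math. Ann.} {\bf 268} (1984).

\bibitem{SV} K.-O.~St\"ohr and J.~F.~Voloch, Weierstrass points and
curves over finite fields, \emph{Proc. London Math. Soc.} {\bf 52}
(1986).

\end{thebibliography}

\end{document}
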